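\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,times}
\parskip=\medskipamount

\newtheorem{Thm}{Theorem}
\newtheorem{Cor}[Thm]{Corollary}
\newtheorem{Prop}[Thm]{Proposition}
\newtheorem{Lemma}[Thm]{Lemma}
\theoremstyle{definition}
\newtheorem{Defn}[Thm]{Definition}
\newtheorem{Notation}[Thm]{Notation}
\newtheorem{Remark}[Thm]{Remark}

\newcommand{\abs}[1]{\left\vert#1\right\vert}
\newcommand{\norm}[1]{\left\Vert#1\right\Vert}
\newcommand{\set}[1]{\left\{#1\right\}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Sg}{\mathfrak{S}}
\newcommand{\eps}{\varepsilon}
\renewcommand{\phi}{\varphi}
\DeclareMathOperator{\cut}{cut}
\DeclareMathOperator{\tr}{tr}
\allowdisplaybreaks[1]

\title[Wick products and odd moments of the singular series]{Wick products, cuts in hypergraphs, and the odd moments of the singular series}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

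\begin{abstract}
We obtain an asymptotic formula for every odd moment of the centered Hardy--Littlewood singular series, and so prove a conjecture of Kuperberg. For the even moments, we improve the error term of Montgomery and Soundararajan. The moments are expectations of Wick products, and M\"obius inversion over incomplete partitions reduces them to sums over tuples of fractions. We bound the tuples with no vanishing subsum using a general result on orderings of weighted hypergraphs. This expresses all the moments through the second and the third. The third moment is evaluated by a separate argument.
\end{abstract}

\maketitle

\section{Introduction}

Let $\mathcal{D}$ be a finite set of integers, and $\nu_p(\mathcal{D})$ the number of residue classes it occupies modulo a prime $p$. The Hardy--Littlewood singular series and its centered version are
\[
\Sg(\mathcal{D}) = \prod_p \Bigl(1 - \frac{\nu_p(\mathcal{D})}{p}\Bigr) \Bigl(1 - \frac{1}{p}\Bigr)^{-\abs{\mathcal{D}}},
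\qquad
\Sg_0(\mathcal{D}) = \sum_{\mathcal{J} \subset \mathcal{D}} (-1)^{\abs{\mathcal{D} \setminus \mathcal{J}}} \Sg(\mathcal{J}).
\]
This article is about the moments
\[
R_k(h) = \sum_{\substack{1 \leq d_1, \ldots, d_k \leq h \\ d_i \text{ distinct}}} \Sg_0(\set{d_1, \ldots, d_k}),
\]
for fixed $k$ and large integer $h$. They arise in several ways.
\begin{itemize}
\item
Under a uniform version of the prime tuples conjecture, they determine the moments of the number of primes in an interval of length $h$ \cite{MS}.
\item
Unconditionally, they determine the moments of the number of integers without small prime factors in such an interval. These were studied in \cite{MV}.
\item
They are expectations of Wick products, that is, of multiple sums from which the diagonals have been removed.
\end{itemize}

It is known \cite{MS} that, with $C_0$ denoting Euler's constant,
\begin{equation}
\label{Eq:R2}
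R_2(h) = - h \log h + A h + O(h^{1/2 + \eps}), \qquad A = 2 - C_0 - \log 2 \pi.
\end{equation}
Montgomery and Soundararajan \cite{MS} proved that, up to an error $O(h^{k/2 - 1/(7k) + \eps})$, $R_k(h)$ equals $(k-1)!! \, (- h \log h + A h)^{k/2}$ for even $k$, and zero for odd $k$. This leaves the size of the odd moments undetermined. Kuperberg \cite{Kup} conjectured that for odd $k \geq 3$,
\[
\abs{R_k(h)} \asymp h^{(k-1)/2} (\log h)^{(k+1)/2},
\]
and proved that $R_3(h) \ll h (\log h)^5$. Bloom and Kuperberg \cite{BK} then obtained the upper bound $h^{(k-1)/2} (\log h)^{O_k(1)}$ for all odd $k$. To our recollection, de la Bret\`eche has recently given an asymptotic formula for $k = 3$, and proposed one for all odd $k$. We have not been able to consult that work or to compare constants. So we claim no priority for $k=3$, and prove that case in full. For odd $k \geq 5$ we know of no earlier asymptotic formula or lower bound.

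We prove the conjecture in the precise form
\[
R_k(h) \sim (-1)^{(k-3)/2} \, \frac{3}{8} \, (k-1) \, k!! \; h^{(k-1)/2} (\log h)^{(k+1)/2}, \qquad k \geq 3 \text{ odd}.
\]
The main step is a product formula with a power saving which does not deteriorate with $k$. For odd $k \geq 5$,
\[
R_k(h) = \binom{k}{3} (k-4)!! \, R_3(h) R_2(h)^{(k-3)/2} + O(h^{k/2 - 1 + \eps}).
\]
Its counterpart for even $k$ replaces the saving $1/(7k)$ above with $1/2$.

Our starting point is the method of Anshelevich \cite{Ans}. He relates monomials to Wick products through posets of incomplete partitions, whose blocks are either open or closed, and derives inversion and product formulas from the M\"obius function. We apply this idea to the Wick products of a sifted set. A related inclusion-exclusion argument appears in \cite{MS}. It reduces the problem to bounding the tuples of fractions which sum to zero but have no vanishing subsum. As in \cite{MV,BK}, we factor the denominators according to which of them each prime divides. The sizes of the factors are weights on a hypergraph, and the absence of vanishing subsums says that every cut of this hypergraph is heavy. The new ingredient is that such a hypergraph has an ordering of its vertices along which the fractions can be counted efficiently.

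In Section~\ref{Sec:Hypergraphs} we prove the result on orderings, which involves no number theory. Section~\ref{Sec:Wick} contains the inversion formula for Wick products, and Section~\ref{Sec:Product} the product formula. In Section~\ref{Sec:Third} we evaluate the third moment. In short Section~\ref{Sec:Consequences} we combine these results.

Throughout, $\ell = \log h$, $e(x) = e^{2 \pi i x}$, $\norm{x}$ is the distance from $x$ to $\mathbb{Z}$, and $[j] = \set{1, \ldots, j}$. The functions $\mu, \phi, \tau, \omega$ have their usual arithmetic meaning, and $c_r$ is the Ramanujan sum. Implied constants may depend on $\eps$ and on fixed parameters such as $k$.

\section{Orderings of weighted hypergraphs}
\label{Sec:Hypergraphs}

\begin{Notation}
\label{Notation:Cost}
Fix $j \geq 2$. An \emph{edge} is a subset $I \subset [j]$ with $\abs{I} \geq 2$. Give each edge a weight $x_I \geq 0$, and each vertex $i \in [j]$ a weight $\theta_i \in [0,1]$. For $A \subset [j]$, let $\cut(A)$ be the total weight of the edges which meet both $A$ and its complement. For $i \notin A$, let
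\[
s(i, A) = \sum_{I \ni i, \; I \cap A \neq \emptyset} x_I + \sum_{I \ni i, \; I \setminus \set{i} \subset A} x_I.
\]
This is increasing in $A$. Given a linear order on $[j]$, let $A_i$ be the set of predecessors of $i$. Then an edge $I \ni i$ is counted in $s(i, A_i)$ zero times if $i$ is its first vertex, twice if $i$ is its last vertex, and once otherwise. The \emph{cost} of $i$ is $(\theta_i - s(i, A_i))_+$, and the cost of the order is the sum of the costs of the vertices. Finally, denote
\[
\eta_2 = \eta_3 = 1, \qquad \eta_4 = \frac{4}{3}, \qquad \eta_j = \frac{j}{2} - 1 \quad (j \geq 5).
\]
\end{Notation}

\begin{Thm}
\label{Thm:Order}
Suppose that $\cut(A) \geq \min_{i \in A} \theta_i$ for every non-empty proper subset $A \subset [j]$. Then some order has cost at most $\eta_j$.
\end{Thm}

\begin{proof}
For $j=2$ the second vertex has cost zero, so let $j \geq 3$. Write $s_{uv} = s(u, \set{v}) = s(v, \set{u})$. The following relations are verified one edge at a time.
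\begin{enumerate}
\item[(a)] $\sum_{i \notin A} s(i, A) \geq 2 \cut(A)$.
\item[(b)] $\cut(\set{u,v}) = \cut(\set{u}) + \cut(\set{v}) - s_{uv}$.
\item[(c)] $s(i, \set{u,v}) \leq s_{iu} + s_{iv}$.
\item[(d)] If $B \cup B' = [j] \setminus \set{i}$, then $s(i, B) + s(i, B') \geq 2 \cut(\set{i})$.
\end{enumerate}
If an order begins with $u$ and $v$, the one of smaller weight first, their total cost is
\[
\lambda(u,v) = \max \bigl( \min(\theta_u, \theta_v), \; \theta_u + \theta_v - s_{uv} \bigr).
\]
Let $\lambda$ be the minimum of this quantity over all pairs. For any $v$, (a) and $\cut(\set{v}) \geq \theta_v$ give
\[
\sum_{u \neq v} (\theta_u + \theta_v - s_{uv}) \leq (j-1) + (j-3) \theta_v \leq 2j - 4.
\]
So $\lambda \leq 1$ for $j = 3$, and $\lambda \leq 4/3$ for $j = 4$.

Begin the order with a minimizing pair $u, v$, and append vertices of cost zero for as long as possible. Let $A$ be the resulting set. If $\abs{A} \geq 3$, let $w$ be its third vertex. Then $s_{wu} + s_{wv} \geq \theta_w$ by (c). Comparing $\lambda$ with $\lambda(w,u)$ and $\lambda(w,v)$, we get
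\begin{equation}
\label{Eq:Three}
\lambda \leq \max \Bigl( 1, \frac{\theta_u + \theta_v + \theta_w}{2} \Bigr) \leq 1 + \frac{1}{2} \min(\theta_u, \theta_v, \theta_w) \leq \frac{3}{2}.
\end{equation}
If $A = [j]$, the cost is $\lambda$, and we are done.

Otherwise, $s(i, A) < \theta_i$ for all $i \notin A$. List these vertices after $A$, once in an arbitrary order and once in the reverse order. By (d), each of them has cost zero in one of the two orders. In the other, its cost is at most $\theta_i - s(i, A)$. So by (a), one of the two orders has cost at most
\begin{equation}
\label{Eq:Average}
\lambda + \frac{1}{2} \sum_{i \notin A} \theta_i - \cut(A).
\end{equation}
It suffices to bound this by $j/2 - 1$. If $\abs{A} = 2$, then $\lambda \leq \cut(A)$ by (b) and the hypothesis, and the bound follows. If $\abs{A} \geq 3$, the hypothesis for the complement of $A$ shows that $\theta_i \leq \cut(A)$ for some $i \notin A$. So \eqref{Eq:Average} is at most
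\[
\lambda + \frac{j - \abs{A} - 1}{2} - \frac{\cut(A)}{2}.
\]
For $\abs{A} = 3$, \eqref{Eq:Three} gives $\lambda \leq 1 + \cut(A)/2$. For $\abs{A} \geq 4$, it gives $\lambda \leq 3/2$. In both cases we obtain at most $j/2 - 1$.
\end{proof}

\begin{Remark}
The value $\eta_4$ is attained when all $\theta_i = 1$, the six two-element edges have weight $1/3$, and the other edges have weight zero.
\end{Remark}

\section{Inversion for Wick products}
\label{Sec:Wick}

\begin{Notation}
\label{Notation:Model}
Fix $\beta \geq 1$. Let $q$ be the product of the primes up to $h^\beta$, and $L = q/\phi(q)$, so that $L \sim e^{C_0} \beta \ell$. For $n$ uniformly distributed modulo $q$, put
\[
F_d = L \, \mathbf{1}_{(n + d, q) = 1} - 1, \qquad X = \sum_{d=1}^h F_d, \qquad W_k = \sum_{\substack{d_1, \ldots, d_k \in [h] \\ \text{distinct}}} F_{d_1} \cdots F_{d_k},
\]
and $V_k = \E X^k$. We call $W_k$ the \emph{Wick product}. The mean of $\prod_{d \in \mathcal{D}} (1 + F_d)$ is the part of the Euler product $\Sg(\mathcal{D})$ with $p \leq h^\beta$. For $\mathcal{D} \subset [h]$, the remaining factors are $1 + O(p^{-2})$. Therefore
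\begin{equation}
\label{Eq:Model}
\E W_j = R_j(h) + O(1) \qquad \text{for } j \leq \beta - 1.
\end{equation}
Since $F_d$ takes only the values $L-1$ and $-1$, we have $F_d^m = a_m F_d + b_m$. Here $a_m, b_m$ are polynomials in $L$, with
\[
a_1 = 1, \quad b_1 = 0, \quad a_2 = L - 2, \quad b_2 = L-1, \quad b_3 = (L-1)(L-2).
\]
Following \cite{Ans}, an \emph{incomplete partition} of $[k]$ is a pair $(\pi, S)$, where $\pi$ is a partition and $S \subset \pi$ is its set of open blocks.
\end{Notation}

\begin{Prop}
\label{Prop:Inversion}
With the sum taken over the incomplete partitions of $[k]$,
\[
W_k = \sum_{(\pi, S)} \; \prod_{B \in \pi} (-1)^{\abs{B} - 1} (\abs{B} - 1)! \prod_{B \in \pi \setminus S} h \, b_{\abs{B}} \prod_{B \in S} a_{\abs{B}} X.
\]
Consequently, as formal power series,
\begin{equation}
\label{Eq:GF}
\sum_{k \geq 0} \E W_k \frac{z^k}{k!} = e^{h b(z)} \sum_{k \geq 0} V_k \frac{a(z)^k}{k!},
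\end{equation}
where $a(z) = \sum_{m \geq 1} (-1)^{m-1} a_m z^m/m$ and $b(z) = \sum_{m \geq 1} (-1)^{m-1} b_m z^m/m$.
\end{Prop}

\begin{proof}
The sum of $F_{d_1} \cdots F_{d_k}$ over the tuples which are constant on the blocks of $\pi$ equals $\prod_{B \in \pi} (a_{\abs{B}} X + h b_{\abs{B}})$. Group these tuples by their partition $\sigma \geq \pi$ into sets of equal entries, and apply M\"obius inversion. Choosing one of the two summands for each block makes it open or closed. The exponential formula then gives \eqref{Eq:GF}.
\end{proof}

\begin{Defn}
A partition of $[k]$ is \emph{principal} if all of its blocks are pairs, apart from one triple when $k$ is odd. Put
\[
\delta_2 = 0, \qquad \delta_3 = \tfrac{1}{2}, \qquad \delta_j = \tfrac{2}{3} \quad (j \geq 4 \text{ even}), \qquad \delta_j = 1 \quad (j \geq 5 \text{ odd}).
\]
Then $\eta_j \leq j/2 - \delta_j$, the sequence $j/2 - \delta_j$ is non-decreasing, and
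\begin{equation}
\label{Eq:Defect}
\sum_{B \in \pi} \delta_{\abs{B}} \geq \delta_k
\end{equation}
for every non-principal partition $\pi$ of $[k]$ without singletons. A sequence $m_0 = 1$, $m_1 = 0$, $m_2, \ldots, m_k$ of functions of $h$ is \emph{nearly Gaussian} if $m_2, m_3 \ll h^{1 + \eps}$ and, for $4 \leq j \leq k$,
\[
m_j = \sum_{\pi \text{ principal}} \; \prod_{B \in \pi} m_{\abs{B}} + O(h^{j/2 - \delta_j + \eps}),
\]
where the sum is over partitions of $[j]$.
\end{Defn}

\begin{Prop}
\label{Prop:Transfer}
If $(V_j)_{j \leq k}$ is nearly Gaussian, so is $(\E W_j)_{j \leq k}$.
\end{Prop}

\begin{proof}
The formal cumulants of a sequence $(m_j)$ are defined by $m_j = \sum_\pi \prod_{B \in \pi} \kappa_{\abs{B}}$. If $m_1 = 0$, then $\kappa_1 = 0$, $\kappa_2 = m_2$, and $\kappa_3 = m_3$. By \eqref{Eq:Defect} and induction, the sequence is nearly Gaussian if and only if $\kappa_j \ll h^{j/2 - \delta_j + \eps}$ for $2 \leq j \leq k$.

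Let $\kappa_j$ be the cumulants of $(V_j)$. The logarithm of \eqref{Eq:GF} is $h b(z) + \sum_i \kappa_i a(z)^i/i!$. So the $j$'th cumulant of $(\E W_j)$ is
\[
\ll L^{O(1)} \bigl( h + \max_{i \leq j} \abs{\kappa_i} \bigr) \ll h^{j/2 - \delta_j + \eps}. \qedhere
\]
\end{proof}

\section{The product formula}
\label{Sec:Product}

\begin{Notation}
For squarefree $r$, let $\xi_r(n) = \mu(r) c_r(n)/\phi(r)$. Thus $\xi_r = \prod_{p \mid r} \xi_p$, where $\xi_p(n)$ equals $-1$ if $p \mid n$ and $1/(p-1)$ otherwise. Let $K(\alpha) = \sum_{d=1}^h e(\alpha d)$. Since $1 + F_d = \prod_{p \mid q} (1 + \xi_p(n+d))$,
\[
X = \sum_\alpha w(\alpha) e(\alpha n), \qquad w(\alpha) = \frac{\mu(r)}{\phi(r)} K(\alpha).
\]
Here $\alpha$ runs over the non-zero elements of $q^{-1} \mathbb{Z}/\mathbb{Z}$, and $r$ is the denominator of $\alpha$. So
\begin{equation}
\label{Eq:Vk}
V_k = \sum_{\alpha_1 + \ldots + \alpha_k = 0} w(\alpha_1) \cdots w(\alpha_k).
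\end{equation}
The \emph{height} of $\alpha$ is the power of two $H$ with $H \leq \min(h, 1/\norm{\alpha}) < 2H$. Then
\[
\norm{\alpha} \leq 1/H, \qquad H \leq r, \qquad \abs{K(\alpha)} \leq 2H, \qquad \abs{w(\alpha)} \leq 2L.
\]
A tuple $(\alpha_1, \ldots, \alpha_j)$ is \emph{primitive} if its sum is zero and no proper non-empty subsum is zero. Let $P_j$ be the sum of $\prod_i \abs{w(\alpha_i)}$ over the primitive $j$-tuples.
\end{Notation}

\begin{Prop}
\label{Prop:Primitive}
For $j \geq 2$, $P_j \ll h^{\eta_j + \eps}$.
\end{Prop}

\begin{proof}
Each $\alpha_i$ is uniquely a sum of components in the groups $p^{-1} \mathbb{Z}/\mathbb{Z}$. For each $p$, the components of $\alpha_1, \ldots, \alpha_j$ sum to zero. So the set of indices at which they are non-zero is either empty or an edge. Let $g_I$ be the product of the primes for which this set is $I$, and let $N = \prod_I g_I$. The denominator of $\alpha_i$ is $r_i = \prod_{I \ni i} g_I$.

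We first discard the tuples with $\omega(N) > \eps \ell$. For given $p$ and $I$, there are at most $(p-1)^{\abs{I} - 1}$ choices of components, and they contribute $(p-1)^{-\abs{I}}$ to $\prod_i \phi(r_i)^{-1}$. Taking $z = e^{j/\eps}$, we see that these tuples contribute at most
\[
h^j z^{-\eps \ell} \prod_{p \mid q} \Bigl( 1 + \frac{2^j z}{p-1} \Bigr) \ll \ell^{O(1)}.
\]
For the other tuples, $\log N \ll \ell^2$. They fall into $\ell^{O(1)}$ classes, in each of which the heights $H_i$ of the $\alpha_i$ are fixed, and $G_I \leq g_I < 2 G_I$ for fixed powers of two $G_I$. Consider a non-empty class, and define
\[
h^{\theta_i} = H_i, \qquad h^{x_I} = 2 j G_I.
\]
Let $A$ be a non-empty proper subset of $[j]$. The subsum $\sum_{i \in A} \alpha_i$ is non-zero, and its distance to $\mathbb{Z}$ is at most $j/\min_{i \in A} H_i$. Its denominator divides the product of $g_I$ over the edges which meet both $A$ and its complement. Hence $\cut(A) \geq \min_{i \in A} \theta_i$. Fix the order provided by Theorem~\ref{Thm:Order}, and let $S_i = h^{s(i, A_i)}$. Each edge $I$ is counted $\abs{I}$ times in $\sum_i s(i, A_i)$, so $\prod_i S_i \asymp \prod_i r_i$.

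We count the tuples in the class by choosing the $\alpha_i$ from the last to the first. On reaching the vertex $i$, there are three kinds of edges $I \ni i$.
\begin{itemize}
\item
If $i$ is first in $I$, then $g_I$ and the components of $\alpha_i$ at the primes dividing $g_I$ are already determined.
\item
If $i$ is neither first nor last in $I$, then $g_I$ is already determined. Let $v$ be the product of these $g_I$.
\item
If $i$ is last in $I$, then $g_I$ is chosen now. Let $u$ be the product of these $g_I$, and $U$ the product of the corresponding $G_I$.
\end{itemize}
The undetermined part of $\alpha_i$ is a fraction with denominator exactly $uv$, lying in a known arc of length $2/H_i$. Since $v$ is fixed and $u \ll U$, distinct fractions of this form differ by $\gg 1/(U^2 v) \asymp 1/S_i$. So there are $\ll 1 + S_i/H_i$ of them. The fraction determines $u$, which can be split into the factors $g_I$ in at most $2^{j \omega(u)} \leq h^{j \eps}$ ways.

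Each tuple has weight $\ll L^j \prod_i H_i/r_i$. So the class contributes
\[
\ll h^{O(\eps)} \prod_i \frac{H_i}{S_i} \Bigl( 1 + \frac{S_i}{H_i} \Bigr)
\ll h^{O(\eps)} \prod_i h^{(\theta_i - s(i, A_i))_+} \leq h^{\eta_j + O(\eps)}. \qedhere
\]
\end{proof}

\begin{Prop}
\label{Prop:Gaussian}
For every $k$, the sequence $(V_j)_{j \leq k}$ is nearly Gaussian.
\end{Prop}

\begin{proof}
Pairs and triples of non-zero elements with sum zero are primitive, so $V_2, V_3 \ll h^{1 + \eps}$. Let $k \geq 4$. For a partition $\pi$ of $[k]$, let $T(\pi)$ be the set of tuples in \eqref{Eq:Vk} whose sum over each block of $\pi$ is zero. These tuples contribute $\prod_{B \in \pi} V_{\abs{B}}$. So it suffices to bound, in absolute value, the contribution of the tuples which lie in $T(\pi)$ for no principal $\pi$, or for more than one.

Every tuple can be split into primitive blocks, none of which is a singleton. For a tuple of the first kind, the resulting partition $\sigma$ is not principal. By Proposition~\ref{Prop:Primitive} and \eqref{Eq:Defect},
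\[
\prod_{B \in \sigma} P_{\abs{B}} \ll h^{k/2 - \delta_k + \eps}.
\]
Now consider $T(\pi) \cap T(\pi')$ for distinct principal $\pi, \pi'$. Some pair $\set{a,b}$ of $\pi'$ is not a block of $\pi$. It is not contained in a triple of $\pi$, since the third entry would then vanish. So $a$ and $b$ lie in different blocks of $\pi$, and one of these blocks is a pair. As $\alpha_a = - \alpha_b$, the entries in this pair are determined by those in the other blocks, and their weight is at most $4 L^2$. Thus the contribution is $\ll h^{\lfloor k/2 \rfloor - 1 + \eps}$.
\end{proof}

\begin{Thm}
\label{Thm:Product}
For even $k \geq 4$,
\[
R_k(h) = (k-1)!! \, R_2(h)^{k/2} + O(h^{k/2 - 2/3 + \eps}).
\]
For odd $k \geq 5$,
\[
R_k(h) = \binom{k}{3} (k-4)!! \, R_3(h) R_2(h)^{(k-3)/2} + O(h^{k/2 - 1 + \eps}).
\]
\end{Thm}

\begin{proof}
Take $\beta = k+1$, and combine Propositions~\ref{Prop:Gaussian} and \ref{Prop:Transfer} with \eqref{Eq:Model}.
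\end{proof}

\section{The third moment}
\label{Sec:Third}

The main term for $k=3$ depends on cancellation in the M\"obius function, so factors of $h^\eps$ can no longer be neglected. In this section, $C$ denotes an absolute constant which may change from line to line. We use the standard estimates $r/\phi(r) \ll \log \log 3r$ and $\sum_{m \leq x} \tau(m)^c \ll_c x (\log 2x)^{O_c(1)}$ without comment.

\begin{Notation}
Let $t = (g, \gamma_1, \gamma_2, \gamma_3)$ run over the quadruples of positive integers for which $N = g \gamma_1 \gamma_2 \gamma_3$ is squarefree. Write $\gamma = \gamma_1 \gamma_2 \gamma_3$ and $r_i = N/\gamma_i$. Call $t$ \emph{proper} if all $r_i > 1$. With $n$ uniform modulo $N$, put
\[
\sigma_t(d) = \E \prod_{i=1}^3 \xi_{r_i}(n + d_i), \qquad
m(t) = \sigma_t(0,0,0) = \frac{1}{\phi(\gamma)} \prod_{p \mid g} \frac{2-p}{(p-1)^2}.
\]
Thus $\abs{m(t)} \leq 1/\phi(N)$. Let $U(t)$ be the sum of $\sigma_t(d)$ over $d \in [h]^3$, and $U^\circ(t)$ the sum over the $d$ with distinct entries. Then
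\begin{equation}
\label{Eq:U}
U(t) = \frac{\mu(g)}{\phi(g)^3 \phi(\gamma)^2} \sum_\alpha K(\alpha_1) K(\alpha_2) K(\alpha_3),
\end{equation}
where $\alpha_i \in \mathbb{Q}/\mathbb{Z}$ has denominator exactly $r_i$, and $\alpha_1 + \alpha_2 + \alpha_3 = 0$. For squarefree $r > 1$, define
\[
\psi(r) = \frac{1}{h \phi(r)} \sum_{d, d' \in [h]} c_r(d - d'), \qquad \chi(r) = 1 - \psi(r),
\]
and set $\chi(1) = 1$. Writing $\chi_i = \chi(r_i)$ and $\psi_i = \psi(r_i)$, let
\[
\Phi(t) = \chi_1 \chi_2 + \chi_1 \chi_3 + \chi_2 \chi_3 - \chi_1 \chi_2 \chi_3, \qquad
\Delta(t) = U(t) - h \, m(t) \psi_1 \psi_2 \psi_3.
\]
Finally, $Y$ is the power of two in $[h^8, 2 h^8)$, and $G = \exp((\log \ell)^3)$.
\end{Notation}

The double sum defining $\psi(r)$ is the sum of $\abs{K(\alpha)}^2$ over the $\alpha$ with denominator $r$. Its diagonal terms contribute $h \phi(r)$, and $\abs{c_r(m)} \leq (r, m)$. These two descriptions give
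\begin{equation}
\label{Eq:psi}
0 \leq \psi(r) \ll \frac{r}{\phi(r)} \min \Bigl( 1, \frac{r}{h} \Bigr), \qquad \abs{\chi(r)} \leq \frac{2 h \tau(r)}{\phi(r)}.
\end{equation}
We also have, for all squarefree $r$,
\begin{equation}
\label{Eq:Mellin}
\chi(r) = \frac{1}{2 \pi i} \int_{\Re s = 1/\ell} \rho(s) h^s v_s(r) \, ds,
\end{equation}
where
\[
\rho(s) = - \frac{2 \zeta(s)}{s (s+1)}, \qquad v_s(r) = \prod_{p \mid r} \frac{p^{1-s} - 1}{p-1}.
\]
Indeed, for $r > 1$ we have $h \phi(r) \chi(r) = -2 \sum_{m \geq 1} (h - m)_+ c_r(m)$, and $\sum_m c_r(m) m^{-s} = \zeta(s) \phi(r) v_s(r)$ has no pole at $s=1$. For $r = 1$, the integral over $\Re s = 2$ equals $1-h$, and crossing the pole adds $h$. On the line of integration, $\rho(s) \ll \abs{s}^{-1} (1 + \abs{s})^{-1/3}$ and $\abs{v_s(r)} \leq (r/\phi(r))^2$.

\begin{Prop}
\label{Prop:Decomposition}
For proper $t$, $U^\circ(t) = \Delta(t) + h \, m(t) \Phi(t)$. Moreover,
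\[
R_3(h) = h \sum_{t \text{ proper}} m(t) \Phi(t) + \sum_{\substack{t \text{ proper} \\ g, \gamma_1, \gamma_2, \gamma_3 < Y}} \Delta(t) + O(1).
\]
\end{Prop}

\begin{proof}
Checking one prime at a time, $\sigma_t(d, d, d') = m(t) c_{r_3}(d - d')/\phi(r_3)$. So M\"obius inversion over the partitions of $[3]$ gives
\[
U^\circ(t) = U(t) - h \, m(t) (\psi_1 + \psi_2 + \psi_3 - 2).
\]
This is the first formula, since $\Phi = \psi_1 \psi_2 \psi_3 - \psi_1 - \psi_2 - \psi_3 + 2$.

Let $d$ have distinct entries. The local factor of $\sigma_t(d)$ at $p \mid N$ is $O(p^{-1})$, and is $O(p^{-2})$ unless $p$ divides some $d_i - d_j$. Hence $\sum_t N^{1/2} \abs{\sigma_t(d)} \ll h$. Expand $F_{d_i} = \sum_{1 < r \mid q} \xi_r(n + d_i)$. A product of three terms has mean zero if some prime divides exactly one of the moduli. Letting $\beta \to \infty$, we see that $\Sg_0(\set{d_1, d_2, d_3})$ is the sum of $\sigma_t(d)$ over proper $t$. Thus $R_3(h) = \sum U^\circ(t)$, and $\sum_{N \geq Y} \abs{U^\circ(t)} \ll 1$.

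Finally, $N \mid r_i r_j$ for $i \neq j$, so \eqref{Eq:psi} gives $\Phi(t) \ll h N^{-1/2 + \eps}$. Therefore also $h \sum_{N \geq Y} \abs{m(t) \Phi(t)} \ll 1$.
\end{proof}

\begin{Prop}
\label{Prop:Main-term}
$\sum_{t \text{ proper}} m(t) \Phi(t) = \frac{9}{4} \ell^2 + O(\ell (\log \ell)^2)$.
\end{Prop}

\begin{proof}
Since $\Sg_0(\set{d,d'}) = \sum_{r > 1} \mu^2(r) c_r(d - d')/\phi(r)^2$, equation~\eqref{Eq:R2} gives
\[
\sum_{r \geq 1} \frac{\mu^2(r) \chi(r)}{\phi(r)} = 1 - \frac{R_2(h)}{h} = \ell + O(1).
\]
If $r_1 = 1$, then $t = (1, r, 1, 1)$ and $m(t) \Phi(t) = 2 \chi(r)/\phi(r)$. So the improper $t$ contribute $O(\ell)$, and we may include them. The sum of $m(t)$ over the $t$ with given $r_1, r_2$ is $1/(\phi(r_1) \phi(r_2))$. Hence
\[
\sum_t m(t) \chi_1 \chi_2 = (\ell + O(1))^2.
\]
It remains to show that $\sum_t m(t) \chi_1 \chi_2 \chi_3 = \frac{3}{4} \ell^2 + O(\ell (\log \ell)^2)$.

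By \eqref{Eq:Mellin}, this sum equals
\begin{equation}
\label{Eq:Triple}
\frac{1}{(2 \pi i)^3} \iiint \prod_{i=1}^3 \rho(s_i) h^{s_i} \; \frac{\prod_{i < j} \zeta(1 + s_i + s_j)}{\zeta(1 + s_1 + s_2 + s_3)} \, \mathcal{H}(s) \, ds
\end{equation}
over the lines $\Re s_i = 1/\ell$. Here the zeta factors and $\mathcal{H}$ together form the Euler product
\[
\prod_p \Bigl( 1 + \frac{1}{p-1} \sum_{i < j} v_{s_i}(p) v_{s_j}(p) - \frac{p-2}{(p-1)^2} v_{s_1}(p) v_{s_2}(p) v_{s_3}(p) \Bigr).
\]
As $v_s(p) = p^{-s} + (p^{-s} - 1)/(p-1)$, the function $\mathcal{H}$ is holomorphic and bounded for $\Re s_i > -1/20$. At $s = 0$ the local factor above is $(1 - 1/p)^{-2}$, so $\mathcal{H}(0) = 1$. Also $\zeta(0) = -1/2$. Thus in the region $\Omega$ where all $\abs{\Im s_i} \leq 1$, the integrand is $h^{s_1 + s_2 + s_3} Q(s) (1 + O(\max_i \abs{s_i}))$, with
\[
Q(s) = \frac{s_1 + s_2 + s_3}{s_1 s_2 s_3 \prod_{i<j} (s_i + s_j)}.
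\]

Write $\langle z \rangle = \min(1, \abs{z})$. For $0 < \Re z \leq 1$ we have the classical bounds
\[
\zeta(1 + z) \ll \langle z \rangle^{-1} \log(2 + \abs{z}), \qquad \zeta(1+z)^{-1} \ll \langle z \rangle \log^7(2 + \abs{z}).
\]
Moreover $\langle s_1 + s_2 + s_3 \rangle \leq \sum_{i < j} \langle s_i + s_j \rangle$. So both the error term on $\Omega$ and the whole integrand off $\Omega$ are dominated by the sum of
\[
\frac{\langle s_1 \rangle + \langle s_1 + s_2 \rangle + \langle s_1 + s_3 \rangle}{\langle s_1 \rangle \langle s_2 \rangle \langle s_3 \rangle \langle s_1 + s_2 \rangle \langle s_1 + s_3 \rangle} \prod_i (1 + \abs{s_i})^{-5/4}
\]
and its permutations. The integral in $s_2$ gives $O(\langle s_1 \rangle^{-1} \log \ell)$, or $O(\log \ell)$ if $\langle s_1 + s_2 \rangle$ is canceled. The same holds for $s_3$. The total is therefore $O(\ell (\log \ell)^2)$.

Similarly, $\abs{Q}$ is at most the sum of $\abs{s_1 s_2 s_3 (s_1 + s_2)(s_1 + s_3)}^{-1}$ and its permutations, and
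\[
\int \frac{\abs{ds_2}}{\abs{s_2 (s_1 + s_2)}} \ll \frac{\log(2 + \ell \abs{s_1})}{\abs{s_1}}.
\]
So $Q$ is integrable. For this term, the region $\abs{\Im s_1} > 1/2$ contributes $O((\log \ell)^2)$. In the rest of the complement of $\Omega$, one of $s_2, s_3$ has imaginary part exceeding $1$ in absolute value. Its integral is $O(1)$, so this part contributes $O(\ell \log \ell)$. Up to an admissible error, we may thus replace the integrand in \eqref{Eq:Triple} with $h^{s_1 + s_2 + s_3} Q(s)$.

Finally, $Q(s)/(s_1 + s_2 + s_3)$ is the Laplace transform of the volume of
\[
\set{x \in [0, \infty)^3 : x_2 + x_3 \leq y_1, \; x_1 + x_3 \leq y_2, \; x_1 + x_2 \leq y_3}.
\]
For $y_1 = y_2 = y_3 = y$, this volume is $y^3/4$. Differentiating the inversion formula in $y$ at $y = \ell$ gives the value $3 \ell^2/4$.
\end{proof}

\begin{Remark}
The constant $3/4$ is the one found by Goldston and Y{\i}ld{\i}r{\i}m \cite{GY} for the third moment of a truncated divisor sum.
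\end{Remark}

We now estimate the sum of $\Delta(t)$. From here on, $t$ is proper and its entries are less than $Y$. For given $g$, a \emph{box} consists of the $t$ with $\Gamma_i \leq \gamma_i < 2 \Gamma_i$, for fixed powers of two $\Gamma_i$. There are $O(\ell^3)$ boxes. By symmetry, we always assume that $\Gamma_1 \geq \Gamma_2 \geq \Gamma_3$.

\begin{Lemma}
\label{Lemma:Absolute}
Fix $g$, a box, and $1 \leq H \leq h$. Consider the terms in \eqref{Eq:U} for which some $\alpha_i$ has height at most $H$. The sum of their absolute values over the box is
\[
\ll \frac{H}{g} \log(2h/H) (\log \ell)^3.
\]
If each term is multiplied by $2^{\omega(\gamma_3)}$, the bound is multiplied by $\ell$.
\end{Lemma}

\begin{proof}
Fix the heights $H_i$, and let $H'$ be the smallest one. Since the $\alpha_i$ sum to zero, the two smallest heights are comparable. So we may write $\set{j,k} = \set{2,3}$ with $H_k \ll H'$.

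Choose $\gamma_2, \gamma_3$ in $O(\Gamma_2 \Gamma_3)$ ways. Next choose $\alpha_1$, a non-zero multiple of $1/r_1$, in $O(g \Gamma_2 \Gamma_3/H_1)$ ways. This determines the components of $\alpha_j$ at the primes dividing $\gamma_k$. The rest of $\alpha_j$ has denominator exactly $g \gamma_1$, and lies in a known arc of length $2/H_j$. Distinct fractions of this form differ by at least $1/(4 g \Gamma_1^2)$, and $H_j \leq r_j \ll g \Gamma_1^2$. So there are $O(g \Gamma_1^2/H_j)$ choices, each of which determines $\gamma_1$ and $\alpha_k$.

Each term is $\ll (\log \ell)^3 H_1 H_2 H_3 \, g^{-3} (\Gamma_1 \Gamma_2 \Gamma_3)^{-2}$, so the total is $\ll (\log \ell)^3 H'/g$. There are $O(\log(2h/H'))$ triples of heights with a given $H'$, and we sum over $H' \leq H$. The weight $2^{\omega(\gamma_3)}$ affects only the first step, where it costs a factor $O(\ell)$.
\end{proof}

\begin{Lemma}
\label{Lemma:PNT}
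Let $1 \leq M \leq h^{100}$, $x \geq G$, and $b_p \ll 1/p$. For every fixed $B$,
\[
\sum_{g \leq x, \; (g, M) = 1} \mu(g) \prod_{p \mid g} (1 + b_p) \ll_B x \ell^{-B}.
\]
\end{Lemma}

\begin{proof}
The summand is $(\mu * f)(g)$, where $f$ is multiplicative, $f(p^\nu) = 1$ for $p \mid M$, and $f(p^\nu) = - b_p$ otherwise. Put $\vartheta = 1/\log \ell$. Separating the primes $p \leq \ell$ and using $\omega(M) \ll \ell$,
\[
\sum_a \abs{f(a)} a^{\vartheta - 1} \ll \prod_{p \mid M} (1 + O(p^{\vartheta - 1})) \ll \ell^C.
\]
For $a \leq \sqrt{x}$, use the prime number theorem in the form $\sum_{m \leq y} \mu(m) \ll y \exp(- c \sqrt{\log y})$, with $y = x/a$. For $a > \sqrt{x}$, use the trivial bound. The sum is then
\[
\ll x \ell^C \bigl( \exp(- c' \sqrt{\log x}) + x^{-\vartheta/2} \bigr),
\]
and $\log x \geq (\log \ell)^3$.
\end{proof}

\begin{Prop}
\label{Prop:Large}
The terms with $g > G$ satisfy $\sum \Delta(t) \ll h$.
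\end{Prop}

\begin{proof}
We first treat $U(t)$. By Lemma~\ref{Lemma:Absolute}, the terms of \eqref{Eq:U} in which some $\norm{\alpha_i} > \ell^5/h$ contribute $O(h)$ in total. In the others, write $\alpha_i = n_i/N$ with $0 < \abs{n_i} \leq \ell^5 N/h$. Then $n_1 + n_2 + n_3 = 0$ and $(n_i, N) = \gamma_i$.

Fix the $n_i$ and the $\gamma_i$, and let $G' \leq g < 2 G'$. Then $g$ runs over the squarefree integers in an interval which are coprime to $n_1 n_2 n_3$. On this interval, $\prod_i K(n_i/(g \gamma))$ has size and total variation $O(h^3 \ell^5)$. By Lemma~\ref{Lemma:PNT} and partial summation, the sum over $g$ is
\[
\ll h^3 \ell^{5 - B} (G' \phi(\gamma))^{-2}.
\]
For $(\gamma_i)$ in a box, $\abs{n_i} \leq T = 16 \ell^5 G' \Gamma_1 \Gamma_2 \Gamma_3/h$. Since $\gamma_i \mid n_i$, the number of choices of $(n_i)$ and $(\gamma_i)$ is at most
\[
\sum_{\substack{n_1 + n_2 + n_3 = 0 \\ 0 < \abs{n_i} \leq T}} \tau(\abs{n_1}) \tau(\abs{n_2}) \tau(\abs{n_3}) \ll T^2 \ell^C,
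\]
by the Cauchy--Schwarz inequality in $n_2$. Summing over $G'$ and the boxes gives $O(h \ell^{C - B})$, which suffices for large $B$.

Expanding $\psi_i = 1 - \chi_i$, it remains to show that $\sum m(t) \prod_{i \in J} \chi_i \ll 1$ for each $J \subset [3]$. Insert \eqref{Eq:Mellin}. Since $\sum \abs{m(t)} \ll \ell^4$, truncating the integrals at $\abs{\Im s_i} \leq \ell^{15}$ costs $O(1)$. For fixed $(s_i)$ and $(\gamma_i)$, the sum over $g$ has the form
\[
\sum_{G < g < Y, \; (g, \gamma) = 1} \mu(g) g^{-1 - \sum_{i \in J} s_i} \prod_{p \mid g} (1 + O(1/p)),
\]
where the factor at $p$ does not depend on $g$. By Lemma~\ref{Lemma:PNT} and partial summation, this is $O(\ell^{C - B})$. The remaining sums and integrals cost a factor $O(\ell^C)$.
\end{proof}

\begin{Prop}
\label{Prop:Small}
The terms with $g \leq G$ satisfy $\sum \Delta(t) \ll h \ell (\log \ell)^{13}$.
\end{Prop}

\begin{proof}
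Put $Z = G^2$, and note that $G$ exceeds every fixed power of $\ell$. We divide the boxes into three classes.

Case I: $\Gamma_2 \Gamma_3 < h/Z$. Then $r_1 \leq 4h/G$, which bounds the height of $\alpha_1$. By Lemma~\ref{Lemma:Absolute} and \eqref{Eq:psi}, the sum of $\abs{\Delta(t)}$ over these boxes and all $g \leq G$ is $O(h \ell^C/G)$.

Case II: $h/Z \leq \Gamma_2 \Gamma_3 \leq \Gamma_1 \Gamma_3 < h Z^2$. There are $O(\ell (\log Z)^2)$ such boxes. By Lemma~\ref{Lemma:Absolute} with $H = h$ and \eqref{Eq:psi}, the sum of $\abs{\Delta(t)}$ over each is $\ll h (\log \ell)^4/g$. Summing over $g \leq G$ gives $O(h \ell (\log \ell)^{13})$.

Case III: $\Gamma_2 \Gamma_3 \geq h/Z$ and $\Gamma_1 \Gamma_3 \geq h Z^2$. The weighted bound in Lemma~\ref{Lemma:Absolute} and \eqref{Eq:psi} give $\sum 2^{\omega(\gamma_3)} \abs{\Delta(t)} \ll h \ell^C$. So at a cost of $O(h)$, we may assume that $\omega(\gamma_3) \leq B_0 \log \ell$, for a large absolute constant $B_0$.

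Now write $\Delta = U^\circ - h m \Phi$. Each monomial of $\Phi$ contains $\chi_2$ or $\chi_3$, and $r_2, r_3 \geq h Z^2$. By \eqref{Eq:psi}, the terms $h m \Phi$ contribute $O(h \ell^C/Z^2)$.

To treat $U^\circ$, fix $g$ and a box. Color the primes independently and uniformly with the colors $1, 2, 3$. For squarefree $\gamma_i$, the expectation of
\[
\prod_{i=1}^3 3^{\omega(\gamma_i)} \mathbf{1}[\text{all primes dividing } \gamma_i \text{ have color } i]
\]
is the indicator that the $\gamma_i$ are pairwise coprime. Given the coloring, define $h \times h$ matrices $M_i$ with zero diagonal by
\[
M_i(d, d') = \sum_{\gamma_i} \frac{3^{\omega(\gamma_i)}}{\phi(\gamma_i)^2} c_{\gamma_i}(d - d') \qquad (d \neq d').
\]
Here $\gamma_i \in [\Gamma_i, 2 \Gamma_i)$ is squarefree, coprime to $g$, and has all its primes of color $i$. For $i=3$ we also keep the restriction on $\omega(\gamma_3)$. Let $D$ be the diagonal matrix with entries $\xi_g(n + d)$, so that $\norm{D} \leq 1$. For squarefree $r$, $\E \, \xi_r(n+d) \xi_r(n+d') = c_r(d-d')/\phi(r)^2$. So by the Chinese remainder theorem, the sum of $U^\circ(t)$ over the box is the average of
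\[
\tr(D M_3 D M_1 D M_2)
\]
over the coloring and over $n$ modulo $g$. The zero diagonals make the three indices distinct.

The trace is at most $\norm{M_3} \norm{M_1}_{\mathrm{HS}} \norm{M_2}_{\mathrm{HS}}$ in absolute value. From $\abs{c_r(m)} \leq (r, m)$ we get $M_i(d,d') \ll \ell^C \tau(\abs{d - d'})^2/\Gamma_i$, and hence
\[
\norm{M_i}_{\mathrm{HS}} \ll \ell^C h/\Gamma_i.
\]
With its constant diagonal restored, $M_3$ is a combination of the matrices $(e(\alpha (d - d')))_{d, d'}$, with non-negative coefficients of size $O(\ell^C/\Gamma_3^2)$. The points $\alpha$ are at least $1/(4 \Gamma_3^2)$ apart. The large sieve inequality \cite{MV-sieve} says that for $\delta$-spaced points, the sum of these matrices has norm at most $h + \delta^{-1}$. Removing the diagonal at most doubles the norm, so
\[
\norm{M_3} \ll \ell^C (1 + h/\Gamma_3^2).
\]
The box therefore contributes
\[
\ll \ell^C \Bigl( \frac{h^2}{\Gamma_1 \Gamma_2} + \frac{h^3}{(\Gamma_1 \Gamma_3)(\Gamma_2 \Gamma_3)} \Bigr) \ll \frac{h \ell^C}{Z}.
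\]
Summing over the boxes and $g \leq G$ gives $O(h \ell^C/G)$.
\end{proof}

\begin{Thm}
\label{Thm:Third}
$R_3(h) = \frac{9}{4} h (\log h)^2 + O \bigl( h \log h \, (\log \log h)^{13} \bigr)$.
\end{Thm}

\begin{proof}
Combine Propositions~\ref{Prop:Decomposition}, \ref{Prop:Main-term}, \ref{Prop:Large}, and \ref{Prop:Small}.
\end{proof}

\section{Consequences}
\label{Sec:Consequences}

\begin{Thm}
\label{Thm:Main}
For every odd $k \geq 3$,
\[
R_k(h) = (-1)^{(k-3)/2} \, \frac{3}{8} \, (k-1) \, k!! \; h^{(k-1)/2} (\log h)^{(k+1)/2} \Bigl( 1 + O \Bigl( \frac{(\log \log h)^{13}}{\log h} \Bigr) \Bigr).
\]
For every even $k \geq 2$,
\[
R_k(h) = (k-1)!! \, (- h \log h + A h)^{k/2} + O(h^{(k-1)/2 + \eps}).
\]
\end{Thm}

\begin{proof}
Insert \eqref{Eq:R2} and Theorem~\ref{Thm:Third} into Theorem~\ref{Thm:Product}, and note that $\binom{k}{3} (k-4)!! = (k-1) \, k!!/6$.
\end{proof}

\begin{Cor}
\label{Cor:Sifted}
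Fix $\beta \geq 4$ and an odd $k \geq 3$. In Notation~\ref{Notation:Model}, the moments of the centered count of integers coprime to $q$ satisfy
\[
V_k \sim \frac{(k-1) \, k!!}{6} \, h^{(k-1)/2} \, (L - \log h)^{(k-3)/2} \Bigl( L - \frac{3}{2} \log h \Bigr)^2.
\]
\end{Cor}

\begin{proof}
Proposition~\ref{Prop:Inversion} gives
\[
V_2 = \E W_2 + h (L-1), \qquad V_3 = \E W_3 + 3 (L-2) \E W_2 + h (L-1)(L-2).
\]
By \eqref{Eq:Model}, \eqref{Eq:R2}, and Theorem~\ref{Thm:Third}, $V_2 \sim h (L - \ell)$ and $V_3 \sim h (L^2 - 3 L \ell + \frac{9}{4} \ell^2)$. Now apply Proposition~\ref{Prop:Gaussian}.
\end{proof}

\begin{Remark}
For the primes near $x$, the role of $L$ is played by $\log x$. Corollary~\ref{Cor:Sifted} thus suggests that, for $h$ at most a small power of $x$, the third central moment of the sum of the von Mangoldt function over an interval of length $h$ is about $h (\log (x/h^{3/2}))^2$. We do not prove this.
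\end{Remark}

\begin{thebibliography}{MV86}

\bibitem[An]{Ans}
M.~Anshelevich, \emph{Product formulas on posets, Wick products, and a correction for the $q$-Poisson process}, arXiv preprint, 2017.

\bibitem[BK]{BK}
T.~F. Bloom and V.~Kuperberg, \emph{Odd moments and adding fractions}, arXiv:2312.09021.

\bibitem[GY]{GY}
D.~A. Goldston and C.~Y. Y{\i}ld{\i}r{\i}m, \emph{Higher correlations of divisor sums related to primes I: triple correlations}, Integers \textbf{3} (2003), A5.

\bibitem[Ku]{Kup}
V.~Kuperberg, \emph{Odd moments in the distribution of primes}, arXiv:2109.03767.

\bibitem[MS]{MS}
H.~L. Montgomery and K.~Soundararajan, \emph{Primes in short intervals}, Comm. Math. Phys. \textbf{252} (2004), 589--617.

\bibitem[MV73]{MV-sieve}
H.~L. Montgomery and R.~C. Vaughan, \emph{The large sieve}, Mathematika \textbf{20} (1973), 119--134.

\bibitem[MV86]{MV}
H.~L. Montgomery and R.~C. Vaughan, \emph{On the distribution of reduced residues}, Ann. of Math. (2) \textbf{123} (1986), 311--333.

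\end{thebibliography}

\end{document}
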